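\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Upper bounds for Lyapunov exponents]{Sharp upper bounds for Lyapunov
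exponents of variations of Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal upper bound for the sum of the $k$ largest Lyapunov
exponents of a variation of Hodge structures over a hyperbolic curve, for
every $k$ and every rank and weight. The bound follows from a Schwarz lemma
for the exponential of a nilpotent Higgs field.

We also determine the variations for which the bound is attained. This answers
a question of Eskin, Kontsevich, M\"oller and Zorich.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how fast flat sections of a
variation of Hodge structures (VHS) can grow along the geodesics of a
hyperbolic curve, and to describe the variations with the fastest growth.

The growth rates are the Lyapunov exponents. In weight one, the sum of the
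positive exponents is the normalized degree of the Hodge bundle
(\cite{Kon97}, \cite{For02}). In higher weight this formula can fail. Eskin,
Kontsevich, M\"oller and Zorich \cite{EKMZ18}, proving a conjecture of Yu
\cite{Yu18}, showed that the degree of a holomorphic subbundle of rank $k$ still
bounds the sum of the $k$ largest exponents from below; see \cite{DD19} and
\cite{YZ26} for further work on this inequality. They also observed that there
are upper bounds depending only on rank and weight. In
\cite[Section~3]{EKMZ18} they pose the problem of making these bounds sharp
and of interpreting geometrically the families that reach them.

In weight one the answer is known. The Schwarz--Pick lemma bounds the
operator norm of the Higgs field, and hence every exponent, by one. See
\cite[Lemma~2.7 and Proposition~3.1]{KM16}, and \cite{For02} for the
Teichm\"uller flow. In higher weight, the estimates that we know of come from
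the curvature of period domains (\cite{GS69}, \cite{Sim90}, \cite{BB20}) and
control the Hilbert--Schmidt norm of the Higgs field. The optimal estimate of
this kind is due to Li \cite{Li22}, see also \cite{DL22}. It bounds the sum of
the squares of the exponents. For Hodge numbers $(1,n,n,1)$ it gives
$\lambda_1\leq\sqrt{n+9}$, and for Hodge numbers $(1,\dots,1)$ in weight $w$ it
gives $\lambda_1\leq\sqrt{w(w+1)(w+2)/6}$. We will see that the best bounds are
$3$ and $w$.

\medskip
\paragraph{\textbf{Lyapunov exponents}}
Let $C=\DD/\Gamma$ be a hyperbolic curve of finite area, with its metric of
curvature $-4$. A polarized complex VHS $\VV$ of rank $r$ on $C$ has Lyapunov
exponents $\lambda_1\geq\dots\geq\lambda_r$ with respect to the geodesic flow.
The basic example is the uniformizing VHS $\UU$, given by a lift of $\Gamma$ to
$\SU(1,1)$. Its exponents are $\pm1$, so those of $\Sym^j\UU$ are
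$j,j-2,\dots,-j$.

The only property of a VHS that we use is that it is a harmonic bundle whose
Higgs field $\theta$ is nilpotent (see Section~\ref{sec:harm}). Consider the
Jordan normal form of $\theta$ at a general point. For each block of size $j+1$
write down the integers $j,j-2,\dots,-j$. We call the resulting list
$\mu_1\geq\dots\geq\mu_r$ the \emph{Jordan weights} of $\VV$ and we put
$m_k=\mu_1+\dots+\mu_k$.

\begin{theorem}\label{thm:main}
Let $\VV$ be a polarized complex VHS on $C$, or more generally a harmonic
bundle with nilpotent Higgs field, and let $0<k<r$.
\begin{itemize}
\item[i)] \textbf{Upper bound.} The Lyapunov exponents satisfy
\begin{equation}\label{eq:main}
\lambda_1+\dots+\lambda_k\;\leq\;\mu_1+\dots+\mu_k .
\end{equation}
\item[ii)] \textbf{Equality.} Equality holds in \eqref{eq:main} if and only if
$\bigwedge^k\VV$ has a direct summand $\Sym^{m_k}\UU\otimes\TT$, where
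$\TT\neq0$ is a unitary flat bundle.
\item[iii)] \textbf{Equality at a break.} Suppose that $\mu_k>\mu_{k+1}$ and
$\mu_k>0$. Then equality holds in \eqref{eq:main} if and only if
\[
\VV\;\cong\;\VV'\oplus\bigoplus_{j\geq\mu_k}\Sym^j\UU\otimes\TT_j ,
\]
where the $\TT_j$ are unitary and all Jordan weights of $\VV'$ are less than
$\mu_k$.
\item[iv)] \textbf{Maximal spectrum.} Equality holds for all $k$ if and only if
$\VV\cong\bigoplus_{j\geq0}\Sym^j\UU\otimes\TT_j$ with $\TT_j$ unitary.
\end{itemize}
\end{theorem}

In Yu's analogy between Lyapunov exponents and slopes of $F$-crystals, part~i)
corresponds to Mazur's inequality and part~iii) to the Newton--Hodge
decomposition of Katz \cite{Kat79}.

\medskip
\paragraph{\textbf{Rank, weight and Hodge numbers}}
Write $r=a(w+1)+b$ with $0\leq b\leq w$. Let $\nu(r,w)$ be the decreasing list
of weights of $a$ Jordan blocks of size $w+1$ and one block of size $b$.
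Given Hodge numbers $h=(h^0,\dots,h^w)$, split each of the sets
$\{p: h^p\geq i\}$, $i\geq1$, into maximal intervals of integers. We call these
intervals the \emph{rows} of $h$. Let $\nu(h)$ be the decreasing list of
weights of Jordan blocks whose sizes are the cardinalities of the rows.

\begin{cor}\label{cor:sharp}
For every $k$, the maximum of $\lambda_1+\dots+\lambda_k$ over all polarized
complex VHS on $C$ of rank $r$ and weight $w$ is $\nu_1+\dots+\nu_k$, where
$\nu=\nu(r,w)$. In particular,
\[\lambda_1\leq\min(w,r-1).\]
The maximum over all polarized complex VHS with Hodge numbers $h$ is given by
the same formula with $\nu=\nu(h)$. If $h$ is symmetric, it is attained by a
real VHS.
\end{cor}

Like the lower bounds of \cite{EKMZ18}, these are bounds for partial sums. They
give the optimal bound $\lambda_k\leq w$ for a single exponent if $k\leq a$. We
do not determine the supremum of a single exponent $\lambda_k$ for general $k$.

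\medskip
\paragraph{\textbf{Extremal families}}
A VHS that comes from a family of projective manifolds is defined over $\ZZ$.
In this case equality restricts the base curve.

\begin{cor}\label{cor:arith}
Let $\VV$ be the complexification of a polarized $\ZZ$-VHS with $\theta\neq0$.
If equality holds in \eqref{eq:main} for one $k$, then $\Gamma$ admits a modular
embedding. If it holds for all $k$, then $\Gamma$ is arithmetic, so that $C$ is
a Shimura curve up to commensurability.
\end{cor}

Teichm\"uller curves (\cite{Moe06}) give non-arithmetic examples of the first
case. The variations in Theorem~\ref{thm:main}~iv) are of the shape that Viehweg
and Zuo found for families reaching the Arakelov bound (\cite{VZ03},
\cite{VZ04}).

\medskip
\paragraph{\textbf{A Schwarz lemma}}
For a tangent vector $\xi$, let $\alpha(\xi)$ be the largest eigenvalue of
$\theta(\xi)+\theta(\xi)^*$. As in the weight one argument of \cite{For02} and
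\cite{KM16}, a pointwise bound for $\alpha$ bounds the top exponent. The main
new ingredient is the following estimate, which does not depend on the rank.

\begin{theorem}\label{thm:schwarz}
Let $\VV$ be a harmonic bundle with $\theta^{m+1}=0$ on a Riemann surface $Y$
with a complete metric of curvature $-4$. For every unit tangent vector $\xi$
and every $\sigma\geq0$,
\begin{equation}\label{eq:schwarz}
\bigl\|\exp\bigl(2\sinh(\sigma)\,\theta(\xi)\bigr)\bigr\|\leq e^{m\sigma}
\qquad\text{and}\qquad \alpha(\xi)\leq m .
\end{equation}
If $\alpha(\xi)=m$ for one unit vector $\xi$, then $\VV$ has a direct summand
$\Sym^m\UU\otimes\TT$ with $\TT\neq0$ unitary.
\end{theorem}

Here and below $\|\cdot\|$ is the operator norm. The second inequality is the
derivative of the first at $\sigma=0$, while nilpotency controls the first as
$\sigma\to\infty$. We connect the two ends by a maximum principle in which
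$\sigma$ is an additional variable.

\medskip
\paragraph{\textbf{Structure of the paper}}
Section~\ref{sec:back} fixes conventions. The inequalities of
Theorem~\ref{thm:schwarz} are proved in Section~\ref{sec:schwarz} and the case
of equality in Section~\ref{sec:equality}. We deduce Theorem~\ref{thm:main} in
Section~\ref{sec:lyap}. Section~\ref{sec:appl} contains the proofs of the
corollaries and consequences for monodromy eigenvalues and for bases of higher
dimension.

\section{Background}\label{sec:back}

\subsection{Harmonic bundles}\label{sec:harm}
A reference for this section is \cite{Sim92}. Hermitian products are linear in
the first variable. Let $(\VV,\nabla)$ be a flat complex vector bundle with a
hermitian metric on a Riemann surface. There is a unique decomposition
\[\nabla=D+\theta+\theta^*\]
with $D$ unitary and $\theta$ an endomorphism-valued $(1,0)$-form. We give
$\VV$ the holomorphic structure $D^{0,1}$. The bundle is \emph{harmonic} if
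$\theta$ is holomorphic. The metric is then real analytic, by elliptic
regularity. If $\theta=T\,dz$ locally, flatness of $\nabla$ implies that the
curvature of $D$ is
\begin{equation}\label{eq:hitchin}
F_D=H\,dz\wedge d\bar z,\qquad H=T^*T-TT^*.
\end{equation}
We call $\VV$ \emph{nilpotent} if $T$ is nilpotent everywhere. This property
is preserved by pullbacks, sums, duals, tensor products and exterior powers.

A polarized complex VHS of weight $w$, with its Hodge metric, is a harmonic
bundle with a $D$-parallel orthogonal decomposition
$\VV=\bigoplus_{p=0}^w\VV^p$ such that $T(\VV^p)\subset\VV^{p-1}$. In particular
$\theta^{w+1}=0$. The Hodge numbers $h^p=\rk\VV^p$ are allowed to be zero.

\subsection{The uniformizing variation}
We equip the unit disc $\DD$ with the metric $|dz|^2/(1-|z|^2)^2$ of curvature
$-4$. A torsion-free discrete subgroup of $\Aut(\DD)=\PU(1,1)$ lifts to
$\SU(1,1)$, and we fix a lift. The standard representation defines the VHS
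$\UU$ of weight one, with $\UU^1$ spanned by $(z,1)$. Its Higgs field has norm
one on unit vectors and is parallel for $D$ and the Levi-Civita connection. If
$T=\theta(\xi)$ for a unit vector $\xi$, then $(T^*,H,T)$ is an
$\mathfrak{sl}_2$-triple, which acts irreducibly on the fiber of $\Sym^j\UU$.

\subsection{Jordan weights}
We define $\mu_i(T)$ and $m_k(T)$ for a nilpotent endomorphism $T$ of a vector
space $V$ as in the introduction. The $\mu_i(T)$ are the weights of an
$\mathfrak{sl}_2$-module structure on $V$ with lowering operator $T$. Thus
their sum is zero, and the weights of a tensor product are the pairwise sums of
the weights of the factors.

\begin{lemma}\label{le:jordan}
The derivation $T_k$ of $\bigwedge^kV$ induced by $T$ satisfies $T_k^{m+1}=0$
if and only if $m\geq m_k(T)$. If $T'$ is nilpotent and
$\rk T^j\leq\rk (T')^j$ for all $j$, then $m_k(T)\leq m_k(T')$.
\end{lemma}

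\begin{proof}
The highest weight of the $\mathfrak{sl}_2$-module $\bigwedge^kV$ is $m_k(T)$.
This gives the first claim. The rank conditions say that $T$ lies in the
closure of the conjugacy class of $T'$ (\cite[Section~6.2]{CM93}). So the second
claim follows from the first.
\end{proof}

For a nilpotent harmonic bundle the ranks of the powers of $\theta$ are
constant outside a discrete set, so its Jordan weights are well defined. By
continuity, the $(m_k+1)$-st power of the Higgs field of $\bigwedge^k\VV$
vanishes everywhere.

\subsection{Lyapunov exponents}
Let $g_t$ be the geodesic flow on the unit tangent bundle $T^1C$. It is ergodic
for the Liouville probability measure. Let $P_t(\xi)$ be the $\nabla$-parallel
transport for time $t$ along the geodesic with initial vector $\xi$. A flat
section $v$ along this geodesic satisfies
\[
\frac{d}{dt}\log|v|
=-\frac{\ip{(\theta(g_t\xi)+\theta(g_t\xi)^*)v}{v}}{|v|^2}.
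\]
Hence, for $t\geq0$,
\begin{equation}\label{eq:transport}
\log\|P_t(\xi)\|\leq\int_0^t\alpha(-g_\tau\xi)\,d\tau .
\end{equation}
For a nilpotent harmonic bundle $\alpha$ is bounded by
Theorem~\ref{thm:schwarz}, so Oseledets' theorem applies. The exponents are
characterized by
\[
\lambda_1+\dots+\lambda_k=\lim_{t\to\infty}\tfrac1t\log\bigl\|{\textstyle\bigwedge^k}P_t(\xi)\bigr\|
\qquad\text{for almost all }\xi .
\]
The sum of all exponents is zero, because $\theta$ has trace zero. This
normalization agrees with the one in \cite{EKMZ18}.

\section{A Schwarz lemma for nilpotent Higgs fields}\label{sec:schwarz}

Let $\VV$ be a harmonic bundle on $\DD$. Throughout, $s=2\sinh\sigma$. We study
the continuous function
\[
\Phi(\xi,\sigma)=\log\|\exp(s\,\theta(\xi))\|
\]
on $T^1\DD\times[0,\infty)$. Since
$e^{sT^*}e^{sT}=1+s(T+T^*)+O(s^2)$, we have
\begin{equation}\label{eq:boundary}
\Phi(\xi,\sigma)=\alpha(\xi)\,\sigma+O(\sigma^2)\qquad\text{as }\sigma\to0 .
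\end{equation}

\subsection{An elliptic operator}
We use the coordinates $(z,\varphi)$ on $T^1\DD$ given by
$\xi=(1-|z|^2)e^{i\varphi}\partial_z$. Let $\Delta_{\rm hor}$ be the
$\Aut(\DD)$-invariant operator on $T^1\DD$ that equals
$4\partial_z\partial_{\bar z}$ at the points over $z=0$. It is well defined, as
this expression is invariant under rotations. The operator
\[
\cL=\Delta_{\rm hor}+4\cosh^2(\sigma)\,\partial_\sigma^2
+4\sinh^2(\sigma)\,\partial_\varphi^2
\]
is elliptic on $M=T^1\DD\times(0,\infty)$, and its coefficients are smooth up
to $\sigma=0$. It annihilates the constants and the function $\sigma$.

We identify $M$ with the set of non-zero tangent vectors
$s\xi=\zeta\partial_z$ and write $\zeta=\zeta_1+i\zeta_2$. In the coordinates
$(z,\zeta)$, at a point with $z=0$ and $\zeta=s>0$, we have
\begin{equation}\label{eq:Lcoord}
\cL=\Delta_z+(4+s^2)^2\,\partial_{\zeta_1}^2+s^4\,\partial_{\zeta_2}^2 ,
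\end{equation}
where $\Delta_z$ is the Euclidean Laplacian in $z$ for fixed $\zeta$. Indeed,
$s=|\zeta|/(1-|z|^2)$ and $\varphi=\arg\zeta$, so that at this point
\[
\Delta_z=\Delta_{\rm hor}+4s\partial_s,\qquad
\partial_{\zeta_1}^2=\partial_s^2,\qquad
\partial_{\zeta_2}^2=s^{-1}\partial_s+s^{-2}\partial_\varphi^2 .
\]
Now use $4+s^2=4\cosh^2\sigma$ and
$\partial_\sigma^2=(4+s^2)\partial_s^2+s\partial_s$.

\subsection{The subsolution property}
The function $\Phi$ need not be smooth. The next proposition says that
$\cL\Phi\geq0$ in the viscosity sense. Nilpotency is not needed here.

\begin{prop}\label{prop:sub}
Let $\psi$ be a smooth function such that $\Phi-\psi$ has a local maximum at a
point of $M$. Then $\cL\psi\geq0$ at this point.
\end{prop}

\begin{proof}
Applying an automorphism of $\DD$ and adding a constant to $\psi$, we may
assume that the point is $(z,\zeta)=(0,s)$ and that $\psi=\Phi$ there. By
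\eqref{eq:hitchin} there is a holomorphic frame near $0$ in which the metric
has matrix
\[1-|z|^2H+O(|z|^3),\qquad H=T^*T-TT^*.\]
Here $\theta=T(z)\,dz$ and $T=T(0)$. Let $g(z)=\exp(sT(z))$ and
$G=g(0)/\|g(0)\|$. Choose unit vectors $v,u$ with $Gv=u$. Then $G^*u=v$, and
$G$ maps $v^\perp$ to $u^\perp$. Since $G$ commutes with $T$,
\[c:=\ip{Tv}{v}=\ip{GTv}{u}=\ip{Tu}{u}.\]
Put $a=(T-c)v\in v^\perp$ and $b=(T^*-\bar c)u\in u^\perp$. Then
\begin{equation}\label{eq:ab}
(T-c)u=Ga,\qquad (T^*-\bar c)v=G^*b .
\end{equation}
On $v^\perp\oplus u^\perp$ consider the vector $p=(a,b)$ and the self-adjoint
operator
\[\Lambda(y,y')=(G^*y',Gy),\]
whose spectrum lies in $[-1,1]$. We bound the three terms of \eqref{eq:Lcoord}
from below, each time by comparing the operator norm with a matrix coefficient.

\emph{The direction of the base.} We make the frame unitary by means of the
square root of the matrix of the metric. The matrix of $g(z)$ becomes
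\[\tilde g(z)=g(z)+\tfrac12|z|^2\bigl(g(0)H-Hg(0)\bigr)+O(|z|^3).\]
Therefore
\begin{align*}
\psi(z,s)&\geq\log|\ip{\tilde g(z)v}{u}|\\
&=\log|\ip{g(z)v}{u}|+\tfrac12|z|^2\bigl(\ip{Hv}{v}-\ip{Hu}{u}\bigr)+O(|z|^3),
\end{align*}
with equality at $z=0$. The first term of the last line is harmonic. By
\eqref{eq:ab},
\[
\ip{Hv}{v}-\ip{Hu}{u}=|a|^2-|G^*b|^2-|Ga|^2+|b|^2 .
\]
We obtain
\begin{equation}\label{eq:hor}
\Delta_z\psi\geq2\ip{(1-\Lambda^2)p}{p}.
\end{equation}

\emph{The directions of the fiber.} Let $\varepsilon\in\{1,i\}$ and
$q=(y,y')\in v^\perp\oplus u^\perp$. For small real $t$ put
$v_t=v+t\varepsilon y$ and $u_t=u+t\bar\varepsilon y'$. Then
\begin{equation}\label{eq:test}
\psi(0,s+\varepsilon t)\geq\psi(0,s)+t\Re(\varepsilon c)
+\log\frac{|\ip{Ge^{\varepsilon t(T-c)}v_t}{u_t}|}{|v_t|\,|u_t|},
\end{equation}
with equality at $t=0$. The matrix coefficient in the numerator equals
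\[
1+\varepsilon^2t^2\Bigl(\tfrac12\ip{Ga}{b}+\ip{Gy}{b}+\ip{Ga}{y'}+\ip{Gy}{y'}\Bigr)+O(t^3).
\]
Comparing second derivatives gives
\[
\frac{d^2}{dt^2}\psi(0,s+\varepsilon t)\Big|_{t=0}\geq
\varepsilon^2\Bigl(\tfrac12\ip{\Lambda p}{p}+2\Re\ip{\Lambda p}{q}+\ip{\Lambda q}{q}\Bigr)-|q|^2
\]
for every $q$. The left hand side is finite, so $p$ is orthogonal to the
eigenspaces of $\Lambda$ for the eigenvalues $\varepsilon^2=\pm1$. We restrict
$\Lambda$ to the sum of the other eigenspaces and take
$q=(1-\varepsilon^2\Lambda)^{-1}\varepsilon^2\Lambda p$. With
\[f(x)=\frac x2+\frac{x^2}{1-x}=\frac{x(1+x)}{2(1-x)}\]
this yields
\begin{equation}\label{eq:vert}
\partial_{\zeta_1}^2\psi\geq\ip{f(\Lambda)p}{p},\qquad
\partial_{\zeta_2}^2\psi\geq\ip{f(-\Lambda)p}{p}.
\end{equation}

\emph{The sum.} For $-1<x<1$ one has the identity
\[
2(1-x^2)+(4+s^2)^2f(x)+s^4f(-x)=\frac{2\bigl(1+(2+s^2)x+x^2\bigr)^2}{1-x^2},
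\]
as one checks by clearing denominators. Together with \eqref{eq:Lcoord},
\eqref{eq:hor} and \eqref{eq:vert} it gives
\begin{equation}\label{eq:square}
\cL\psi\geq2\,\Bigl|(1-\Lambda^2)^{-1/2}\bigl(1+(2+s^2)\Lambda+\Lambda^2\bigr)p\Bigr|^2\geq0 .
\end{equation}
This proves the proposition.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of the inequalities \eqref{eq:schwarz}]
We pass to the universal cover $\DD$. It suffices to treat the pullbacks of
$\VV$ under $z\mapsto\rho z$ for $\rho<1$, since we can then let $\rho\to1$.
So we may assume that $\|\theta(\xi)\|\leq c_0(1-|z|^2)$ for all unit vectors
$\xi$ at $z$. As $\theta^{m+1}=0$,
\[
\Phi(\xi,\sigma)\leq\log\sum_{j=0}^m\frac{\bigl(c_0(1-|z|^2)s\bigr)^j}{j!}.
\]
Hence $\Phi-m\sigma$ is bounded above. Moreover, the right hand side tends to
zero as $|z|\to1$, uniformly for bounded $\sigma$, and as $\sigma\to0$,
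uniformly in $z$.

Let $\delta>0$ and $\psi=m\sigma+\delta\sqrt\sigma$. If $\Phi-\psi$ is positive
somewhere, these estimates show that it attains its maximum in $M$. But
$\cL\psi=4\cosh^2(\sigma)\psi''<0$, contradicting Proposition~\ref{prop:sub}.
Letting $\delta\to0$ we get $\Phi\leq m\sigma$. The inequality $\alpha\leq m$
now follows from \eqref{eq:boundary}.
\end{proof}

\section{Equality in the Schwarz lemma}\label{sec:equality}

The case $m=0$ is trivial. In the two lemmas below, $\VV$ is a harmonic bundle
on $\DD$ with $\theta^{m+1}=0$, where $m\geq1$, and $\alpha(\xi_0)=m$ for some
$\xi_0\in T^1\DD$.

\subsection{Propagation of equality}

\begin{lemma}\label{le:hopf}
We have $\Phi=m\sigma$ on all of $M$.
\end{lemma}

\begin{proof}
We follow E.~Hopf's barrier argument. Let $F=\Phi-m\sigma\leq0$. By
Proposition~\ref{prop:sub}, if $\beta$ is smooth and $\cL\beta>0$ on an open
subset of $M$, then for $\delta>0$ the function $F+\delta\beta$ has no local
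maximum in this set.

Suppose first that $F$ vanishes at some but not all points of $M$. Then there
is a closed coordinate ball $\{|x|\leq R\}$ in $M$ on which $F<0$, except at one
boundary point $x_1$ where $F=0$. For large $K$, ellipticity shows that
$\beta=e^{-K|x|^2}-e^{-KR^2}$ satisfies $\cL\beta>0$ near $x_1$. On a small
sphere about $x_1$ we have $F+\delta\beta<0$ if $\delta$ is small. The value at
$x_1$ is zero, so there is a local maximum inside the sphere. This is a
contradiction.

Suppose next that $F<0$ on $M$. Choose coordinates $x$ on $T^1\DD$, centered at
$\xi_0$ and defined for $|x|\leq1$. For large $K$, the function
$\beta=\sigma+K\sigma^2-|x|^2$ satisfies $\cL\beta>0$ for $\sigma\leq1$. Choose
$\sigma_0>0$ with $\sigma_0+K\sigma_0^2<1$. On the boundary of the compact set
$\{\beta\geq0,\ 0\leq\sigma\leq\sigma_0\}$ we have $\beta=0$ or
$\sigma=\sigma_0$. So for small $\delta$ the inequality $F+\delta\beta\leq0$
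holds on the boundary, and hence on the whole set. Thus
$F(\xi_0,\sigma)\leq-\delta\sigma$ for $\sigma\leq\sigma_0$. By
\eqref{eq:boundary} this contradicts $\alpha(\xi_0)=m$.
\end{proof}

\subsection{A subbundle with parallel Higgs field}
Call a subbundle $S\subset\VV$ \emph{homogeneous} if it is invariant under $D$,
$\theta$ and $\theta^*$, and if $\theta|_S$ is parallel for $D$ and the
Levi-Civita connection. Then $S$ and $S^\perp$ are flat, and both are harmonic
bundles.

\begin{lemma}\label{le:homog}
There is a homogeneous subbundle $S$ with $\theta^m|_S\neq0$.
\end{lemma}

\begin{proof}
Fix $\sigma>0$ and put $\kappa=e^{-2\sigma}$. For $\xi\in T^1\DD$ let
\[
g=\exp(s\theta(\xi)),\qquad Q(\xi)=e^{2m\sigma}-g^*g,\qquad N(\xi)=\ker Q(\xi).
\]
By Lemma~\ref{le:hopf}, $N(\xi)\neq0$ is the space of vectors on which $g$
attains its norm. We move a given $\xi$ to $(z,\varphi)=(0,0)$ and go through
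the proof of Proposition~\ref{prop:sub} with $\psi=m\sigma$ and an arbitrary
unit vector $v\in N(\xi)$. Since $\cL\psi=0$, equality holds in \eqref{eq:hor}
and in \eqref{eq:square}.

We have $2+s^2=\kappa+\kappa^{-1}$. So \eqref{eq:square} gives
$\Lambda p=-\kappa p$, that is,
\begin{equation}\label{eq:eigen}
G^*b=-\kappa a,\qquad Ga=-\kappa b .
\end{equation}
Comparing first derivatives in \eqref{eq:test} gives $c=m/(2\cosh\sigma)$. By
\eqref{eq:ab} and \eqref{eq:eigen} we conclude that, for every $\xi$,
\begin{equation}\label{eq:relation}
\theta(\xi)^*+\kappa\,\theta(\xi)-me^{-\sigma}=0\qquad\text{on }N(\xi).
\end{equation}

Let $g'=\partial_zg(0)$. We claim that $g'v=0$ and $g'^*u=0$. First,
$\ip{g'v}{u}=0$, because $\partial_z\psi=0$ at $z=0$. Along the real axis
$z=t$, replace $v$ and $u$ in the proof of \eqref{eq:hor} by the unit vectors
in the directions $v+ty$ and $u+ty'$, where $y\perp v$ and $y'\perp u$. This
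adds
\[
\frac{2\Re\bigl(\ip{g'y}{u}+\ip{g'v}{y'}\bigr)}{\|g(0)\|}
+2\Re\ip{Gy}{y'}-|y|^2-|y'|^2
\]
to the right hand side of \eqref{eq:hor}. As \eqref{eq:hor} is an equality,
this expression is never positive. So its linear part vanishes, and the claim
follows.

We pull back $(\VV,D)$ to $T^1\DD$. Over $z=0$, the derivatives $\partial_z$ and
$\partial_{\bar z}$ in our frame are the covariant derivatives in the
horizontal directions. The claim therefore says that the horizontal derivatives
of $Q$ vanish on $N$.

Choose an open set $O\times I$ in the coordinates $(z,\varphi)$ on which
$\dim N$ is constant, so that $N$ is a smooth subbundle there. Let $v$ be a
smooth section of $N$. Differentiating $Qv=0$ shows that the horizontal
derivatives of $v$ lie in $N$. Now apply \eqref{eq:relation} to $v$ and
differentiate in the horizontal direction of type $(1,0)$. Since $\theta$ is
holomorphic, the term $\theta(\xi)^*$ has derivative zero, and we get
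\begin{equation}\label{eq:parallel}
(D\theta)\,v=0 .
\end{equation}
For the vertical direction write $T=\theta(\xi)$ and $a=(T-c)v$ again. We have
$\partial_\varphi g=isTg$. By \eqref{eq:ab} and \eqref{eq:eigen},
\[
Q\,\partial_\varphi v=is(g^*gT-T^*g^*g)v=ise^{2m\sigma}(\kappa^2+\kappa)a,
\qquad Qa=e^{2m\sigma}(1-\kappa^2)a .
\]
Consequently
\begin{equation}\label{eq:vertical}
\partial_\varphi v-\frac{is\kappa}{1-\kappa}(T-c)v\in N .
\end{equation}

For $z\in O$ let $S_z=\sum_{\varphi\in I}N(z,\varphi)$. After shrinking $O$
these spaces form a smooth subbundle $S$, locally spanned by sections
$v(\cdot,\varphi)$ as above. It contains the vectors $\partial_\varphi v$ and the
horizontal derivatives of $v$, so it is invariant under $D$. It is invariant
under $\theta$ by \eqref{eq:vertical}, and then under $\theta^*$ by
\eqref{eq:relation}. By \eqref{eq:parallel} it is homogeneous.

Being flat, $S$ extends to a flat subbundle on $\DD$. The extension is
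homogeneous by real analyticity. On $O\times I$ we have
$\|g|_S\|=e^{m\sigma}$. If $\theta^m|_S$ were zero, this would contradict
\eqref{eq:schwarz} for $S$ and $m-1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:schwarz}]
On the universal cover, the sum of all homogeneous subbundles is homogeneous
and invariant under deck transformations. It descends to a homogeneous
subbundle $S$ on $Y$, and $\theta^m|_S\neq0$ by Lemma~\ref{le:homog}.

The parallel section $\theta|_S$ of $\End(S)\otimes\Omega^1_Y$ is annihilated by
the curvature. At the center of the disc, $\Omega^1$ has curvature
$2\,dz\wedge d\bar z$. So by \eqref{eq:hitchin} we have $[H,T]=-2T$ on $S$, where
$T=\theta(\xi)$ for a unit vector $\xi$. Thus $(T^*,H,T)$ makes each fiber of
$S$ an $\mathfrak{sl}_2$-module, and its highest weight is $m$.

Let $\TT\subset\Hom(\Sym^m\UU,S)$ consist of the maps that commute with $\theta$
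and $\theta^*$. It is non-zero, and it is a $D$-invariant subbundle because
both Higgs fields are parallel. On $\TT$ we have $\nabla=D$, so $\TT$ is a
unitary flat bundle. The evaluation map $\Sym^m\UU\otimes\TT\to S$ is flat, and
it is injective by Schur's lemma. Its image is invariant under $D$, $\theta$
and $\theta^*$. Hence the orthogonal complement of the image in $\VV$ is flat,
too.
\end{proof}

\section{Lyapunov exponents of nilpotent harmonic bundles}\label{sec:lyap}

In this section $C=\DD/\Gamma$ has finite area and we prove
Theorem~\ref{thm:main}.

\subsection{Flat subbundles}
The following semisimplicity statement is well known (compare \cite{Del87} and
\cite{Sim90}). We include a short proof.

\begin{lemma}\label{le:fixed}
Every flat subbundle $\WW$ of a nilpotent harmonic bundle on $C$ is invariant
under $D$, $\theta$ and $\theta^*$. In particular $\WW$ is a nilpotent harmonic
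bundle and a direct summand. A flat map between nilpotent harmonic bundles is
$D$-parallel and commutes with the Higgs fields.
\end{lemma}

\begin{proof}
An endomorphism preserves a subspace $W$ of dimension $k$ if and only if the
induced derivation preserves the line $\bigwedge^kW$. So we may assume that
$\WW$ has rank one. A local flat generator $v$ satisfies
$\partial_z|v|^2=-2\ip{Tv}{v}$ and
\[
\partial_z\partial_{\bar z}\log|v|^2
=2\,\frac{|Tv|^2+|T^*v|^2}{|v|^2}-4\,\frac{|\ip{Tv}{v}|^2}{|v|^4}\geq0 .
\]
Equality holds only if $v$ is an eigenvector of $T$ and of $T^*$. The form
$d\log|v|^2$ is defined on all of $C$, and it is bounded by
Theorem~\ref{thm:schwarz}. Apply Stokes' theorem to compact subsurfaces bounded
by horocycles whose lengths tend to zero. It shows that the Laplacian of
$\log|v|^2$ has integral zero, so equality holds everywhere. For the last claim,
apply the first one to the graph of the map.
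\end{proof}

Thus an isomorphism of flat bundles between nilpotent harmonic bundles
preserves the Jordan weights and the Lyapunov exponents.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main} i) and ii)]
Let $\alpha_k$ be the function $\alpha$ of the bundle $\bigwedge^k\VV$. By
Lemma~\ref{le:jordan}, Theorem~\ref{thm:schwarz} applies to this bundle with
$m=m_k$. From \eqref{eq:transport} and Birkhoff's theorem we get
\[
\lambda_1+\dots+\lambda_k\leq\int_{T^1C}\alpha_k\leq m_k .
\]
If equality holds, then $\alpha_k=m_k$ somewhere, and Theorem~\ref{thm:schwarz}
provides the summand. Conversely, such a summand has top exponent $m_k$.
\end{proof}

\subsection{Splitting at a break}
Write $x_+=\max(x,0)$. For a nilpotent harmonic bundle $\WW$ and $\tau\in\RR$ put
\[
d(\WW,\tau)=\sum_i(\mu_i(\WW)-\tau)_+-\sum_i(\lambda_i(\WW)-\tau)_+ .
\]

\begin{lemma}\label{le:defect}
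We have $d(\WW,\tau)\geq0$. If $d(\WW,\tau)=0$ and $|\tau|<\mu_1(\WW)$, then
$\Sym^2\UU$ is a flat subbundle of $\End(\bigwedge^l\WW)$ for some $l$.
\end{lemma}

\begin{proof}
Let $l$ be the number of exponents greater than $\tau$. By
Theorem~\ref{thm:main}~i),
\[
\sum_i(\lambda_i-\tau)_+=\sum_{i\leq l}(\lambda_i-\tau)
\leq\sum_{i\leq l}(\mu_i-\tau)\leq\sum_i(\mu_i-\tau)_+ .
\]
Suppose that $d(\WW,\tau)=0$ and $|\tau|<\mu_1$. Then $\mu_i-\tau$ takes both
signs, so equality in the last step forces $0<l<\rk\WW$. Hence $m_l>0$. By
Theorem~\ref{thm:main}~ii), $\bigwedge^l\WW$ has a summand
$\Sym^{m_l}\UU\otimes\TT$. Its endomorphism bundle contains
$\End(\Sym^{m_l}\UU)$, and hence $\Sym^2\UU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} iii) and iv)]
The exponents of $\Sym^j\UU\otimes\TT_j$ equal its Jordan weights, and the
exponents of $\VV'$ are less than $\mu_k$ by i). So the stated decompositions
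imply equality.

For the converse, let $\mathbf G$ be the complex Zariski closure of the
monodromy group of $\UU\oplus\VV$. It is reductive by Lemma~\ref{le:fixed}, and
its action on $\UU$ gives a surjection onto $\SL_2(\CC)$. Let $\mathbf G_2$ be the
kernel. Exactly one simple ideal of the Lie algebra of $\mathbf G$ is not
contained in that of $\mathbf G_2$. The corresponding connected normal subgroup
$\mathbf G_1$ maps isomorphically onto the simply connected group $\SL_2(\CC)$.
Thus $\mathbf G=\mathbf G_1\times\mathbf G_2$, and
\[
\VV\cong\bigoplus_i\Sym^{j_i}\UU\otimes\WW_i ,
\]
where the $\WW_i$ are irreducible and $\mathbf G_1$ acts trivially on them. Each
$\WW_i$ is a flat subbundle of $\Hom(\Sym^{j_i}\UU,\VV)$, so it is a nilpotent
harmonic bundle.

Suppose that equality holds at $k$, where $\mu_k>\mu_{k+1}$ and $\mu_k>0$. Put
$\tau=\mu_k-\frac12$. Then
\[
\sum_i(\mu_i-\tau)_+=m_k-k\tau=\sum_{i\leq k}(\lambda_i-\tau)\leq\sum_i(\lambda_i-\tau)_+ ,
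\]
so $d(\VV,\tau)=0$. Both exponents and Jordan weights add in tensor products.
Therefore
\[
0=d(\VV,\tau)=\sum_i\sum_{n=0}^{j_i}d(\WW_i,\tau-j_i+2n),
\]
and every term vanishes.

Consider a summand with $j_i+\mu_1(\WW_i)\geq\mu_k$ and suppose that
$\mu_1(\WW_i)\geq1$. The numbers $\tau-j_i+2n$ are not integers. They increase
in steps of two, the first is less than $\mu_1(\WW_i)$, and the last is
positive. So one of them has absolute value less than $\mu_1(\WW_i)$. By
Lemma~\ref{le:defect}, $\Sym^2\UU$ embeds into some $\End(\bigwedge^l\WW_i)$.
The embedding is $\mathbf G$-equivariant. This is impossible, since
$\mathbf G_1$ acts trivially on the target only.

Hence for each such summand $\mu_1(\WW_i)=0$, that is, $\WW_i$ is unitary and
$j_i\geq\mu_k$. We take $\VV'$ to be the sum of the other summands. This proves
iii).

For iv) we may assume $\theta\neq0$. Apply iii) with $k$ equal to the number of
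positive Jordan weights. Then $\VV'$ has no positive Jordan weight, so it is
unitary.
\end{proof}

\section{Applications to variations of Hodge structures}\label{sec:appl}

\subsection{The optimal constants}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
In weight $w$, all Jordan blocks of $T=\theta(\xi)$ have size at most $w+1$.
Among the partitions of $r$ with this property, $(w+1,\dots,w+1,b)$ is the
largest in the dominance order. Equivalently, it has the largest rank in each
power. If the Hodge numbers are $h$, then
\[
\rk T^j\leq\sum_{p=j}^w\min(h^{p-j},\dots,h^p)=\sum_{\text{rows }J}(|J|-j)_+ .
\]
The right hand side is the rank of the $j$-th power of a nilpotent matrix with
blocks of sizes $|J|$. In both cases Lemma~\ref{le:jordan} gives
$m_k\leq\nu_1+\dots+\nu_k$, and the upper bound follows from
Theorem~\ref{thm:main}~i).

For each row $J$, shift the Hodge grading of $\Sym^{|J|-1}\UU$ so that it
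occupies the degrees in $J$. The sum over all rows has Hodge numbers $h$ and
Lyapunov spectrum $\nu(h)$. Taking $h^p=a+1$ for $p<b$ and $h^p=a$ otherwise
realizes $\nu(r,w)$.

If $h$ is symmetric, then $p\mapsto w-p$ permutes the rows. A fixed row gives a
Tate twist of a symmetric power of the real VHS $\UU$. Two rows that are
exchanged give the sum of a complex VHS and its conjugate. So the example is
real.
\end{proof}

The following table lists the optimal bounds in some common cases.
\[
\begin{array}{|c|c|c|c|c|}
\hline
\text{Hodge numbers} & \text{sizes of the rows} & \lambda_1 & \lambda_1+\lambda_2 & \sum_{\lambda_i>0}\lambda_i\\
\hline
(g,g),\ g\geq2 & 2,\dots,2 & 1 & 2 & g\\
\hline
(1,n,1) & 3,1,\dots,1 & 2 & 2 & 2\\
\hline
(2,n,2),\ n\geq2 & 3,3,1,\dots,1 & 2 & 4 & 4\\
\hline
(1,1,1,1) & 4 & 3 & 4 & 4\\
\hline
(1,n,n,1) & 4,2,\dots,2 & 3 & 4 & n+3\\
\hline
(1,1,1,1,1) & 5 & 4 & 6 & 6\\
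\hline
\end{array}
\]
A VHS that reaches a bound of Corollary~\ref{cor:sharp} also gives equality in
\eqref{eq:main}, so it is described by Theorem~\ref{thm:main}. For instance,
$\lambda_1=w$ holds exactly if $\VV$ has a summand $\Sym^w\UU\otimes\TT$ with
$\TT\neq0$ unitary.

\subsection{Arithmeticity}
The monodromy of $\Sym^2\UU$ is the adjoint representation of $\Gamma$. We say
that $\Gamma$ \emph{admits a modular embedding} if two conditions hold. First,
the traces of this representation are integers of a totally real number field.
Second, each of its Galois conjugates is either unitary or the adjoint of a
homomorphism $\Gamma\to\PU(1,1)$ that has an equivariant holomorphic map
$\DD\to\DD$.

We use two theorems of Deligne on a polarized $\ZZ$-VHS over $C$. Every
irreducible summand of its complex local system underlies a polarized complex
VHS, whose grading is unique up to shift (\cite[Proposition~1.13]{Del87}). The
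identity component of its algebraic monodromy group is semisimple
(\cite[4.2.9]{Del71}).

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
Suppose that equality holds for one $k$. As $\theta\neq0$, we have $m_k>0$. By
Theorem~\ref{thm:main}~ii), $\Sym^2\UU$ is a summand of $\End(\bigwedge^k\VV)$,
which is defined over $\ZZ$. We now argue as in \cite[Proposition~4.4]{KM16}.

The traces of $\Sym^2\UU$ are algebraic integers. Its Galois conjugates are
again summands, so there are finitely many of them and each is a polarized
complex VHS. Each conjugate preserves a quadratic form as well as a hermitian
form. Hence it has real traces, and its Hodge numbers are symmetric. By
irreducibility they are $(3)$ or $(1,1,1)$. In the first case the conjugate is
unitary. In the second case its monodromy lies in $\mathrm{SO}(2,1)$, and the
period map goes to one of the two discs in the conic of isotropic lines. This
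is the required equivariant map.

Suppose that equality holds for all $k$. By Theorem~\ref{thm:main}~iv), the
monodromy group of $\VV$ lies in the image $L$ of
$\SU(1,1)\times\prod_j\mathrm U(\rk\TT_j)$. The group $L$ is the identity
component of a real algebraic group. Since $\theta\neq0$, it has a projection
$\pi:L\to\PU(1,1)$ with compact kernel, which recovers the inclusion of
$\Gamma$.

Let $\mathbf M$ be the algebraic monodromy group of $\VV$ over $\QQ$. Then
$\mathbf M(\RR)^0\subset L$. The connected group $\pi(\mathbf M(\RR)^0)$ contains
a subgroup of finite index in $\Gamma$, so it is all of $\PU(1,1)$. Thus
$\pi(\mathbf M(\ZZ)\cap\mathbf M(\RR)^0)$ is an arithmetic lattice. It contains a
subgroup of finite index in $\Gamma$, and so $\Gamma$ is arithmetic.
\end{proof}

\subsection{Closed geodesics and other bases}
As Theorem~\ref{thm:schwarz} is a pointwise statement, it also applies to
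individual geodesics.

\begin{cor}
Let $\VV$ be a nilpotent harmonic bundle on $C$. Let $a_1,\dots,a_r$ be the
eigenvalues of the monodromy along a closed geodesic of length $\ell$, ordered
by decreasing absolute value. Then
\[|a_1\cdots a_k|\leq e^{m_k\ell}.\]
If equality holds for one closed geodesic, then equality holds in
\eqref{eq:main}.
\end{cor}

\begin{proof}
Apply \eqref{eq:transport} and Theorem~\ref{thm:schwarz} to $\bigwedge^k\VV$. In
the case of equality we have $\alpha_k=m_k$ at some unit vector, so
$\bigwedge^k\VV$ has a summand as in Theorem~\ref{thm:main}~ii).
\end{proof}

\begin{cor}
Let $\VV$ be a polarized complex VHS with Hodge numbers $h$ on a complex manifold
of any dimension, and let $\nu=\nu(h)$. The parallel transport $P$ along a path
of length $\ell$ for the Kobayashi--Royden metric satisfies
\[\log\bigl\|{\textstyle\bigwedge^k}P\bigr\|\leq(\nu_1+\dots+\nu_k)\,\ell .\]
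Here the Kobayashi--Royden metric is normalized to have curvature $-4$ on $\DD$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:schwarz} to the pullback of $\bigwedge^k\VV$ under each
holomorphic disc, using $m_k\leq\nu_1+\dots+\nu_k$. This bounds $\alpha_k(\xi)$
by $\nu_1+\dots+\nu_k$ times the Kobayashi--Royden norm of $\xi$. Now integrate
along the path.
\end{proof}

In particular, the upper bounds of Corollary~\ref{cor:sharp} hold for the
geodesic flow on ball quotients of holomorphic sectional curvature $-4$. Since
the Teichm\"uller metric is the Kobayashi metric (\cite{Roy71}), they also hold
for a VHS on the moduli space of curves and every ergodic probability measure
of the Teichm\"uller flow.

\end{document}
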